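\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\A{\mathbb A}\def\bP{\mathbb P}
\def\x{\mathbf x}\def\y{\mathbf y}\def\z{\mathbf z}\def\w{\mathbf w}\def\e{\mathbf e}
\def\cS{\mathcal S}\def\cQ{\mathcal Q}\def\cV{\mathcal V}\def\cL{\mathcal L}
\def\cE{\mathcal E}\def\cO{\mathcal O}\def\cB{\mathcal B}\def\cM{\mathcal M}
\def\SL{\mathrm{SL}}\def\Mp{\mathrm{Mp}}

\begin{document}
\title[Hasse Principle for nodal intersections of quadrics]{The analytic Hasse Principle for nodal intersections of quadrics in $\bP^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
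Let $X$ be an intersection of two quadrics over $\Q$, in $n\geq7$ variables, whose only singularity is one ordinary double point. We prove the Hardy--Littlewood asymptotic formula for $X$, under the necessary assumption that $X$ contains no rational plane when $n=7$. This treats the general singular intersection of two quadrics, unconditionally, in a range that passes the square-root barrier. The proof rests on an equidistribution theorem for a sparse family of Kneser neighbours.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $F_1,F_2$ be integral quadratic forms in $n$ variables which cut out a complete intersection $X\subseteq\bP^{n-1}$. Since the work of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD}, a great deal has been known about the Hasse Principle for $X$. Counting the rational points has proved harder. Borrowing a term from Arala \cite{Arala}, we say that $X$ satisfies the \emph{Analytic Hasse Principle} for a weight $W$ on $\R^n$ if
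\begin{equation}\label{ahp}
\sum_{\substack{\z\in\Z^n\\F_1(\z)=F_2(\z)=0}}W\left(\frac{\z}{B}\right)=\mathfrak S\mathfrak JB^{n-4}+o(B^{n-4})\qquad(B\to\infty).
\end{equation}
Here $\mathfrak J=\int W\,d\tau_\infty$ and $\mathfrak S=\prod_p\tau_p(\Z_p^n)$ are the singular integral and series, where $\tau_\infty$ and $\tau_p$ are the Leray measures $d\z/dF_1\,dF_2$ on the smooth locus of the cone over $X$.

The usual approach to \eqref{ahp} is the circle method. Square-root cancellation in each exponential sum leads to an error term $B^{n/2}$, which is admissible only for $n\geq9$. This is the \emph{square-root barrier}. Table \ref{known} lists the main general results. They all come with a power saving, and some restrict the weight. Certain diagonal pairs in $8$ variables are treated in \cite{BM2}.

\begin{table}[htbp]
\caption{The Analytic Hasse Principle for two quadrics}\label{known}
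\begin{tabular}{|c|c|c|}
\hline
$n\geq$ & Conditions on $X$ & Author(s)\\
\hline
$14$ & non-singular or with one node & Birch \cite{Birch}\\
$11$ & non-singular & Munshi \cite{Munshi}\\
$10$ & non-singular & Li, Rydin Myerson \& Vishe \cite{LMV}\\
$9$ & non-singular & Kim \& Yeon \cite{KY}\\
$9$ & two singular points over $\Q(i)$ & Browning \& Munshi \cite{BM}\\
$10$ & two singular points over $\Q(\sqrt{-k})$ & Arala \cite{Arala}\\
\hline
\end{tabular}
\end{table}

The pencils in \cite{BM} and \cite{Arala} contain a form of corank $2$, which is a condition of codimension $2$. In this paper we treat the \emph{general} singular intersection, which has exactly one singular point, an ordinary double point or \emph{node}. We do so for every $n\geq7$.

We first put such an $X$ in normal form. Let $r=n-2$. The node is rational, and exactly one member of the pencil is singular there. So there are coordinates $(u,v,\x)$, with $\x=(x_1,\ldots,x_r)$, in which the node is $[0:1:\mathbf0]$ and the equations are $F(u,\x)=0$ and $G(u,\x)=uv$. The form $Q(\x)=F(0,\x)$ defines the tangent cone, so it is non-singular. Completing the square gives $F=Q(\x)-cu^2$, and adding a linear form to $v$ removes $u$ from $G$. We have $c\neq0$, as otherwise $[1:0:\mathbf 0]$ would be singular. After rescaling, $X$ is given by
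\begin{equation}\label{model}
\begin{cases}Q(\x)=u^2\\G(\x)=uv,\end{cases}
\end{equation}
with $Q,G$ integral. The variety
$$Y=\{Q=G=0\}\subseteq\bP^{r-1}$$
is smooth of codimension $2$, since a singular point $\x$ of $Y$ would give a singular point $[0:0:\x]$ of $X$. A line on $Y$ spans, with the node, a plane on $X$.

\begin{thm}\label{main}
Let $n\geq7$, and suppose that $X$ has exactly one geometric singular point, which is a node. If $n=7$, suppose that $X$ contains no plane defined over $\Q$. Then \eqref{ahp} holds for every continuous compactly supported $W$. It also holds, with the corresponding $\mathfrak S$, when $\z$ is restricted to a residue class.
\end{thm}

The condition on planes is necessary, because a rational plane has measure zero and contributes $\gg B^3$ points. By M\"obius inversion, Theorem \ref{main} gives the Manin--Peyre asymptotic formula for $X$ and the equidistribution of its rational points. A typical example with $n=7$ is
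$$x_1^2+\cdots+x_5^2=u^2,\qquad x_1^2+2x_2^2+\cdots+5x_5^2=uv.$$
Our method does not give a power saving, and it does not apply to non-singular $X$.

We do not detect the two equations with additive characters. For a given $u=d$, the system \eqref{model} asks for a point $\x/d$ on the affine quadric $\cV=\{Q=1\}$ such that $\x$ lies on $Y$ modulo $d$. Such points belong to Kneser neighbours of $\Z^r$ \cite{Kneser}, as we now explain.

Write $\langle\x,\y\rangle=Q(\x+\y)-Q(\x)-Q(\y)$ and $\cQ=\{Q=0\}\subseteq\bP^{r-1}$. Call an odd prime \emph{good} if $\cQ$ and $Y$ have smooth reduction there. Let $\cS$ be a finite set of primes containing all those that are not good. Let $d$ be square-free and prime to $\cS$. A point $P\in\cQ(\Z/d\Z)$ has a lift $\x\in\Z^r$ with $d^2\mid Q(\x)$, and we call
\begin{equation}\label{nb}
L_P=\Z\,\frac{\x}{d}+\{\y\in\Z^r:d\mid\langle\x,\y\rangle\}
\end{equation}
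a \emph{neighbour of level $d$}. Put $\Q_\cS=\prod_{p\in\cS}\Q_p$. For a continuous compactly supported function $\varphi$ on $\cV(\R)\times\cV(\Q_\cS)$ and a lattice $\Lambda\subseteq\Q^r$, let
$$N(\Lambda)=\sum_{\substack{\y\in\Lambda\otimes\Z[1/\cS]\\Q(\y)=1}}\varphi(\y),\qquad
E(\Lambda)=N(\Lambda)-\int\varphi\,d\sigma\prod_{p\notin\cS}\sigma_p(\cV(\Z_p)),$$
where $\sigma$ and $\sigma_p$ are the Leray measures $d\y/dQ$.

\begin{thm}\label{notmain}
Let $r\geq5$, and if $r=5$ suppose that $Y$ contains no line defined over $\Q$. Let $q$ be composed of primes in $\cS$, and let $b\in\Z$. Then
$$\sum_{\substack{d\leq D\\d\equiv b\,(\mathrm{mod}\,q)}}\ \sum_{P\in Y(\Z/d\Z)}E(L_P)=o(D^{r-2}),$$
where $d$ runs over square-free integers prime to $\cS$.
\end{thm}

If $P$ ran over all of $\cQ$, this would be a case of the equidistribution of Hecke points (see \cite{COU} and \cite{Chenevier}). However, $Y$ carries a proportion of only about $1/d$ of the points of $\cQ$, and it has a finite automorphism group.

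Our starting point is that a neighbour of level $d'm$ is obtained from one of level $d'$ by a step of level $m$. It therefore suffices to find cancellation for small $m$, uniformly in the base lattice, and we may take $m$ to factor in a convenient way. The use of the factorization of a typical modulus goes back to Hooley \cite{Hooley}; see also \cite{KS}. To find the cancellation we write the theta function of the neighbours as a trace from level $m$, in the spirit of Eichler's commutation relation \cite{Eichler}. We then unfold it by a device used by Nelson \cite{Nelson}. This plays the part of the conductor lowering in \cite{BM} and \cite{Munshi}. It leaves a sum of length $\sqrt m$, which we estimate by playing the prime factors of $m$ against each other. Finally, as in \cite{EMM}, we must show that lattices with very short vectors are negligible. We do so by a divisor switching argument which bounds a moment in terms of a smaller power of itself.

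Section \ref{prelim} contains lattice point estimates, \S\ref{unfold} the unfolding, \S\ref{expsums} the exponential sums and \S\ref{cusp} the treatment of short vectors. Theorem \ref{notmain} is proved in \S\ref{average}, and Theorem \ref{main} in \S\ref{end}. The hypotheses of Theorem \ref{notmain} are in force throughout.

\section{Preliminaries}\label{prelim}

Implied constants may depend on $Q$, $G$, the fixed weights and $\varepsilon$. The letter $\delta$ denotes a small positive constant which may change from line to line, and $e(t)=e^{2\pi it}$. Fix a Euclidean norm and an orthogonal splitting $\y=\y_++\y_-$ of $\R^r$ such that $\langle\y,\y\rangle=|\y_+|^2-|\y_-|^2$. Dual lattices and Fourier transforms are taken with respect to $\langle\ ,\ \rangle$.

A lattice $\Lambda\subseteq\R^r$ with successive minima $\lambda_i$ has $\asymp\prod_i\max(1,R/\lambda_i)$ points of length at most $R$. We put
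$$\alpha(\Lambda)=\#\{\y\in\Lambda:|\y|\leq1\}.$$
Call $\Lambda$ \emph{admissible} if $Q(\Lambda)\subseteq\Z$ and its covolume is at most that of $\Z^r$. Then its covolume is $\asymp1$ and $[\Lambda^*:\Lambda]\ll1$. Its vectors of length less than $1$ span a totally isotropic subspace, so
\begin{equation}\label{alpha}
\alpha(\Lambda)\ll\max(1,\lambda_1^{-\lfloor r/2\rfloor}).
\end{equation}
An admissible lattice is \emph{bounded} if $\alpha(\Lambda)\leq A$, for a parameter $A$ on which constants may then depend. Such a lattice has a basis matrix which is $O(1)$, as is its inverse.

\begin{lemma}\label{count}
Let $\Lambda$ be admissible and $R\geq1$. Let $\rho(N)$ be the number of $\y\in\Lambda$ with $Q(\y)=N$ and $|\y|\leq R$.
\begin{enumerate}
\item We have $\rho(N)\ll R^{r-2}+R^{r-5/2}\alpha(\Lambda)$.
\item We have $(\sum_N\rho(N)^2)^{1/2}\ll R^{r-1}+R^{r-2}\alpha(\Lambda)$.
\item If $\Lambda$ is bounded, then $O((1+R/k)^{r-2})$ of these $\y$ lie in any one class modulo $k\Lambda$.
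\item If $1/R\ll\mu\ll1$ and $N\ll\mu R^2$, then $O(\mu^\delta R^{r-2}\alpha(\Lambda))$ of these $\y$ satisfy $G(\y)\ll\mu R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any lattice $L$ with $Q(L)\subseteq\Z$, put
$$\Theta_L(t,\z)=\sum_{\y\in L}e(tQ(\y)+\langle\y,\z\rangle)\exp(-\pi|\y|^2/R^2).$$
By Dirichlet's theorem we can attach to each $t$ a reduced fraction $a/q$ for which
$$H=H(t)=\left(q^2/R^2+R^2(qt-a)^2\right)^{-1}$$
lies in $[1/2,R^2]$. For every integer $k\geq1$ we have
\begin{equation}\label{meas}
\mathrm{meas}\{t\in[0,1]:H(t)\geq H,\ k\mid q\}\ll(kH)^{-1}.
\end{equation}
Split $\y$ into classes modulo $qL$ and apply Poisson summation. This writes $\Theta_L$ as a sum over $\w\in L^*$ of Gaussian integrals, multiplied by the Gauss sums $\sum_{\y\in L/qL}e((aQ(\y)+\langle\y,\w\rangle)/q)$. These sums are at most $(q^rn_q)^{1/2}$ in modulus, where $n_q$ is the order of the $q$-torsion of $L^*/L$. Hence the term indexed by $\w$ is
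\begin{equation}\label{theta}
\ll\frac{n_q^{1/2}}{\mathrm{covol}(L)}R^{r/2}H^{r/4}\exp(-\pi H|\w-q\z|^2).
\end{equation}
The lattice $L^*$ has $O(\alpha(L^*)\max(s,s^r))$ non-zero points of length at most $s$, so
\begin{equation}\label{dual}
\sum_{\w\in L^*\setminus\{\mathbf0\}}\exp(-\pi H|\w|^2/2)\ll\alpha(L^*)H^{-1/2}.
\end{equation}
Thus $\Theta_\Lambda(t,\mathbf0)\ll R^{r/2}H^{r/4}(1+\alpha(\Lambda)H^{-1/2})$. Integrating this and its square with the help of \eqref{meas} gives (i) and (ii), since $r\geq5$.

For (iii), fix one solution $\y_0$. The others are $\y_0+k\y$ with $kQ(\y)+\langle\y_0,\y\rangle=0$ and $|\y|\leq2R/k$. Their number is $\ll\int_0^1|\Theta_\Lambda(kt,t\y_0)|\,dt$, with $R$ replaced by $1+2R/k$. For bounded $\Lambda$, \eqref{theta} gives $\Theta_\Lambda\ll R^{r/2}H^{r/4}$ uniformly in $\z$, and we conclude as before.

For (iv), we may assume that $T=\mu^{-1/(4r)}$ is large. Part (i) deals with $|\y|\leq R/T$. For the other $\y$, the smoothness of $Y$ shows that $\y/|\y|$ is within $O(1/T)$ of the real cone over $Y$. It is therefore within $O(1/T)$ of one of $O(T^{r-3})$ isotropic unit vectors $\e$. Let $\e'=\e_+-\e_-$, and write $\y=a\e+b\e'+\w$ with $\w$ orthogonal to $\e$ and $\e'$. Then $|a|\asymp|\y|$ and $|\w|\ll|\y|/T$. From $N=ab+Q(\w)$ we get $b\ll R/T^2$. The isometry $(a,b,\w)\mapsto(a/T,Tb,\w)$ of $Q$ sends $\y$ to a vector of length $O(R/T)$, and multiplies $\alpha$ by $O(T^r)$. By (i) the total is
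$$\ll T^{r-3}\left((R/T)^{r-2}+R^{r-5/2}T^r\alpha(\Lambda)\right)\ll T^{-1}R^{r-2}\alpha(\Lambda).\qedhere$$
\end{proof}

We next recall the local structure of neighbours. For a good prime $p$ and $P\in\cQ(\F_p)$, the lattice $\cO_P=L_P\otimes\Z_p$ is isometric to $\Z_p^r$. It meets $\Z_p^r$ in
$$P^\perp=\{\y\in\Z_p^r:\langle\y,P\rangle\equiv0\,(\mathrm{mod}\,p)\}.$$
A vector $\y\notin\Z_p^r$ lies in $\cO_P$ if and only if $Q(\y)\in\Z_p$ and $p\y$ is an integral vector reducing to $P$. If $\Lambda$ is a neighbour of level $d$, and $P\in\cQ(\Z/m\Z)$ with $m$ prime to $d$, we write $\Lambda_P$ for the neighbour of level $dm$ given by the Chinese Remainder Theorem. We have $\alpha(\Lambda_P)\ll m\,\alpha(\Lambda)$ and $E(\Lambda)\ll\alpha(\Lambda)$.

\begin{lemma}\label{hecke}
Let $\Lambda$ be a neighbour of level $d$. Let $k>1$ be a product of at most three distinct primes, all larger than $T$, outside $\cS$ and prime to $d$. Then
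$$\sum_{P\in\cQ(\Z/k\Z)}E(\Lambda_P)\ll k^{r-2}\alpha(\Lambda).$$
The sum is $o(k^{r-2})$ as $T\to\infty$, uniformly for bounded $\Lambda$.
\end{lemma}

\begin{proof}
On $\cV(\Q_p)$ the function $\sum_P1_{\cO_P}$ equals $1$ on $p^{-1}\Z_p^r\setminus\Z_p^r$, is $O(p^{r-3})$ on $\Z_p^r$, and vanishes elsewhere. Lemma \ref{count}(i) gives $N(h^{-1}\Lambda)\ll h^{r-2}\alpha(\Lambda)$ for $h\mid k$. Hence
$$\sum_PN(\Lambda_P)=N(k^{-1}\Lambda)+O(k^{r-2}\alpha(\Lambda)/T).$$
Since $\#\cQ(\Z/k\Z)=k^{r-2}(1+O(1/T))$, the first claim follows.

For the second we use the classical formula for a fixed form in $r\geq5$ variables: the number of solutions of $Q(\x)=k^2$ in a fixed residue class, counted with a fixed continuous compactly supported weight in $\x/k$, is $k^{r-2}$ times the product of the local densities, up to $o(k^{r-2})$. (See \cite{Birch} or \cite{HB}. By \eqref{meas} and \eqref{theta}, the arcs with $H\leq\varepsilon k^2$ contribute $O(\varepsilon^{1/4}k^{r-2})$, and finitely many major arcs remain.) In a bounded basis of $\Lambda$ there are finitely many possible forms and congruence conditions, and the real weights form a relatively compact family. So the formula is uniform. The densities at $p\mid k$ are $1+o(1)$, and the result follows.
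\end{proof}

\section{Unfolding the theta function}\label{unfold}

From now until the end of \S\ref{average}, we take $\varphi=\varphi_\infty\otimes\varphi_\cS$ to be the restriction of a compactly supported Schwartz--Bruhat function on $\R^r\times\Q_\cS^r$.

For $p\notin\cS$ let $\beta_p\ll1$ be a real function on $\cQ(\F_p)$ whose sum is zero. It will be chosen in \S\ref{expsums}. For a neighbour $\Lambda$ of level $d$, and square-free $m$ prime to $d$ and $\cS$, put
$$\cB_m(\Lambda)=\sum_{P\in\cQ(\Z/m\Z)}N(\Lambda_P)\prod_{p\mid m}\beta_p(P).$$
Define functions on $\Q_p^r$ by
$$b_p=\sum_P\beta_p(P)1_{\cO_P},\qquad a_p=\sum_P\beta_p(P)1_{P^\perp},\qquad c_p=b_p-a_p.$$
Thus $a_p$ and $c_p$ are the restrictions of $b_p$ to $\Z_p^r$ and to its complement. All three are invariant under $\Z_p^\times$, and $c_p\ll1$.

We use the Weil representation $\omega$ attached to $Q$ and to the standard character $\psi$ of $\A/\Q$ \cite{Weil}. It is a representation of the metaplectic double cover $\Mp$ of $\SL_2(\A)$ on Schwartz--Bruhat functions on $\A^r$. Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $t(a)=\mathrm{diag}(a,a^{-1})$. Then $n(x)$ acts as multiplication by $\psi(xQ)$. For real $a>0$, the element $t(a)$ acts on the real component by $\Phi(\y)\mapsto a^{r/2}\Phi(a\y)$. For $p\notin\cS$ the group $K_p=\SL_2(\Z_p)$ lifts to $\Mp$. Its Weyl element acts as the Fourier transform and its diagonal elements act by dilation, so it fixes $1_{\Z_p^r}$ and each $1_{\cO_P}$. Finally, $\SL_2(\Q)$ lifts to $\Mp$, and
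$$\theta(g,\Phi)=\sum_{\y\in\Q^r}(\omega(g)\Phi)(\y)$$
is left invariant under it.

\begin{lemma}\label{trace}
Let $I_p\subseteq K_p$ consist of the matrices that are upper triangular modulo $p$. Then $a_p$ is fixed by $I_p$, and $\sum_{\kappa\in K_p/I_p}\omega(\kappa)a_p=b_p$.
\end{lemma}

\begin{proof}
The function $1_{P^\perp}$ is fixed by the upper triangular matrices in $K_p$. Its Fourier transform is $p^{-1}1_M$, where $M=\Z_p^r+\cO_P$. This is fixed by $n(p\Z_p)$, so $1_{P^\perp}$ is fixed by $I_p$. Take $1$ and $n(j)w$, for $0\leq j<p$, as coset representatives, where $w$ is the Weyl element. The trace of $1_{P^\perp}$ is then $1_{P^\perp}$ plus the indicator function of $\{\y\in M:Q(\y)\in\Z_p\}=\Z_p^r\cup\cO_P$. So the trace is $1_{\Z_p^r}+1_{\cO_P}$. Now use $\sum_P\beta_p(P)=0$.
\end{proof}

For $h\mid m$ and $\y\in\Q^r$, put
$$F_{m,h}(\y)=\prod_{p\mid h}c_p(\y)\prod_{p\mid m/h}a_p(\y)\prod_{p\nmid m}1_{\Lambda\otimes\Z_p}(\y).$$
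For a function $F$ on $\Q^r$, define a seminorm by
$$\|F\|_U^2=\sum_N\Big(\sum_{Q(\y)=N,\ |\y|\leq U}|F(\y)|\Big)^2.$$
Let $s\leq3$, and let $(M_j,2M_j]$ be $s$ disjoint intervals with $M_1\cdots M_s=Z^2$. By a \emph{product weight} we mean a function $\xi(p_1\cdots p_s)=\xi_1(p_1)\cdots\xi_s(p_s)$, where $|\xi_j|\leq1$ and $\xi_j$ is supported on primes in $(M_j,2M_j]$ that are outside $\cS$ and prime to $d$. For $J\subseteq\{1,\ldots,s\}$ write $p_J=\prod_{j\in J}p_j$ and $M_J=\prod_{j\in J}M_j$.

\begin{prop}\label{afe}
If $\Lambda$ is a bounded neighbour and $\xi$ is a product weight, then
$$\sum_m\xi(m)\cB_m(\Lambda)\ll1+Z^\varepsilon\sup U^{2-r/2}\Big\|\sum_m\xi'(m)F_{m,p_J}\Big\|_U.$$
The supremum is over $J$, over product weights $\xi'$, and over $1\leq U\leq Z^{1+\varepsilon}/M_J$.
\end{prop}

\begin{proof}
Let $\Phi[b]$ be the function on $\A^r$ with component $\varphi$ at $\infty$ and $\cS$, component $b_p$ at $p\mid m$, and component $1_{\Lambda\otimes\Z_p}$ elsewhere. We use the same notation for other components at $p\mid m$. Then
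$$\cB_m(\Lambda)=\int_{\A/\Q}\theta(n(x),\Phi[b])\psi(-x)\,dx.$$
By the Dixmier--Malliavin theorem \cite{DM}, $\varphi_\infty$ is a finite sum of functions $\int h(g)\omega(g)\varphi'\,dg$, with $\varphi'$ Schwartz and $h$ smooth of compact support on the real metaplectic group. Moreover $\Phi[b]$ is fixed by a compact open subgroup that contains every $K_p$ with $p\notin\cS$ and depends only on $\varphi_\cS$. Hence $\cB_m(\Lambda)$ is a finite sum of integrals
$$\mathcal I=\int_{\SL_2(\Q)\backslash\Mp}f(g)\,\theta(g,\Phi[b])\,dg,$$
in which $\varphi_\infty$ has been replaced by some $\varphi'$. Here $f$ is bounded, compactly supported, right invariant under these $K_p$, and independent of $m$ and $\Lambda$. By Lemma \ref{trace} we may replace $\Phi[b]$ by $\prod_{p\mid m}(p+1)\,\Phi[a]$.

Let $\varpi(x)=\exp(-\pi x^2/2)-2\exp(-2\pi x^2)$. By Poisson summation, the sum of $\varpi(|\cdot|)$ over the non-zero points of any plane lattice of covolume $1$ equals $1$. So the function
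$$\Psi=\varpi(|\cdot|/\sqrt m)\otimes1_{m\widehat\Z\times\widehat\Z}$$
on $\A^2$ satisfies $\sum_{\gamma\in n(\Q)\backslash\SL_2(\Q)}\Psi((0,1)\gamma g)=1$ for all $g$. Insert this into $\mathcal I$ and unfold. Write
$$g=n(x)\,t(1/\ell)\,t(1/U)\,\kappa,$$
where $\ell\in\Q_{>0}$, $U>0$ is placed at the real place, and $\kappa$ lies over $\mathrm{SO}_2(\R)\times\SL_2(\widehat\Z)$. The measure is a constant multiple of $U\,dx\,dU\,d\kappa$. The value $\Psi((0,1)g)$ is zero unless $\ell\in\Z$ and $\kappa_p\in I_p$ for every $p\mid m$ with $p\nmid\ell$. In that case it is $\varpi(\ell U/\sqrt m)$. We remove $t(1/\ell)$ by left invariance and a dilation of $x$.

Now integrate over $\kappa_p$ for $p\mid m$. This turns $(p+1)a_p$ into $a_p$ if $p\nmid\ell$, and into $b_p=a_p+c_p$ if $p\mid\ell$. With $\Upsilon(x)=\sum_{\ell\geq1}\varpi(\ell x)$, we find that $\mathcal I$ is a constant multiple of
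$$\sum_{h\mid m}\int_0^\infty\Upsilon\Big(\frac{hU}{\sqrt m}\Big)\iint f(g)\,\theta\big(g,\Phi[a_{m/h}c_h]\big)\,dx\,d\kappa\ U\,dU,\qquad g=n(x)t(1/U)\kappa,$$
where $\kappa$ now has components only at $\infty$ and $\cS$.

The support of $f$ forces $U\gg1$. The decay of $\Upsilon$ lets us assume $U\leq Z^{1+\varepsilon}/M_J$ when $h=p_J$. Since $\int_0^\infty\varpi=0$, the function $\Upsilon$ is bounded. Its Mellin transform is $\zeta(z)$ times that of $\varpi$, and decays rapidly on $\mathrm{Re}\,z=\varepsilon$. Mellin inversion therefore separates the variables $p_j$ in $\Upsilon$, at a cost of $Z^{O(\varepsilon)}$.

It remains to bound the integral over $x$, after summing over $m$. Uniformly in $\kappa$, the function $\omega(\kappa)(\varphi'\otimes\varphi_\cS)$ decays rapidly at the real place and has bounded denominators at $\cS$. We clear these denominators by a fixed dilation, which does not affect the other components. By Cauchy--Schwarz and Parseval's identity on $\A/\Q$, the integral is
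$$\ll U^{-r/2}\Big\|\sum_m\xi'(m)F_{m,p_J}\Big\|_{UZ^\varepsilon},$$
up to a negligible error. Renaming $U$ and $\varepsilon$ gives the result.
\end{proof}

\section{Exponential sums}\label{expsums}

Let $p$ be a good prime. Over $\overline\F_p$ we can write $2Q=\sum x_i^2$ and $2G=\sum\theta_ix_i^2$ with the $\theta_i$ distinct. For $\y\in\F_p^r$ put
$$S_p(\y)=\sum_{\substack{\x\in\F_p^r\\Q(\x)=G(\x)=0}}e\left(\frac{\langle\x,\y\rangle}p\right).$$
We will use the standard \emph{dimension bound}: an affine variety over $\F_p$ of dimension $k$ and bounded degree contains $O(U^k)$ points from any cube of side $U$, where $1\leq U\leq p$.

\begin{lemma}\label{sp}
We have $\#Y(\F_p)=p^{r-3}(1+O(1/p))$. For $\y\neq\mathbf0$ we have $S_p(\y)\ll p^{(r-1)/2}$. Moreover $S_p(\y)\ll p^{(r-2)/2}$, unless $r$ is odd and $\y$ lies in a certain variety of codimension at least $2$ and bounded degree.
\end{lemma}

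\begin{proof}
Detect both equations with additive characters and evaluate the Gauss sums. The point count follows at once, as every member of the pencil has rank at least $r-1$ and at most $r$ members are singular. For $\y\neq\mathbf0$ we get $S_p(\y)=p^{-1}\sum_qT_q(\y)$. Here $q$ runs over the $p+1$ members of the pencil, and $T_q$ is the analogous sum over $\{q=0\}$. Let
$$f_\y(t)=\sum_iy_i^2\prod_{j\neq i}(\theta_j-t)\in\F_p[t].$$
This polynomial determines each $y_i^2$, so it is non-zero.

Suppose $q=G-tQ$ is non-singular. For even $r$ we have $T_q\ll p^{r/2-1}+p^{r/2}1_{f_\y(t)=0}$. For odd $r$ we have $T_q=\pm p^{(r-1)/2}\big(\frac{f_\y(t)}p\big)$, with a sign independent of $t$. By Weil's bound the sum over $t$ is then $O(p^{r/2})$, unless $f_\y$ is a square over $\overline\F_p$. Such $\y$ form a variety of dimension at most $(r+1)/2\leq r-2$.

The remaining $O(1)$ members satisfy $T_q\ll p^{r/2}$, except that we only get $T_q\ll p^{(r+1)/2}$ when $r$ is odd and $\y$ lies in one of the varieties
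\begin{equation}\label{exc}
y_i=0,\qquad\sum_{j\neq i}\frac{y_j^2}{\theta_j-\theta_i}=0.
\end{equation}
These have codimension $2$.
\end{proof}

We now choose $\beta_p$. If $r=5$, let $\nu_p(P)$ be the number of $\F_p$-lines on $Y$ through $P$. If $r\geq6$, let $\nu_p=0$. Put
\begin{equation}\label{beta}
\beta_p=1_Y-\nu_p-\gamma_p,
\end{equation}
where the constant $\gamma_p=p^{-1}+O(p^{-2})$ makes the sum over $\cQ(\F_p)$ vanish. We regard $\beta_p$ also as a function on $\F_p^r$ supported on the non-zero isotropic vectors. Then
\begin{equation}\label{ft}
a_p(\y)=\frac1p\sum_{\x\in\F_p^r}\beta_p(\x)\,e\left(\frac{\langle\x,\y\rangle}p\right)\qquad(\y\in\Z_p^r).
\end{equation}
For $r=5$, let $\cE_p\subseteq\F_p^5$ be the set of points that satisfy \eqref{exc} for some $i$.

\begin{lemma}\label{ap}
We have $a_p\ll p^{(r-3)/2}$, and the mean of $a_p^2$ over $\F_p^r$ is $O(p^{r-4})$. If $r=6$ then $a_p\ll p$. If $r=5$ then $a_p\ll p^{1/2}$ outside $\cE_p$.
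\end{lemma}

\begin{proof}
We have $a_p(\mathbf0)=0$. All but the last claim now follow from \eqref{ft}, Lemma \ref{sp}, the bound $T_Q\ll p^{r/2}$ and Plancherel's identity.

Let $r=5$, and consider the connected quartic curve $C=Y\cap\y^\perp$. It is ample on $Y$, so it is not supported on a single line. If all its geometric components have degree at most $2$, it therefore contains a conic or two meeting lines. Their plane lies on a member of the pencil, which must be a cone. Then $\y^\perp$ is tangent to this cone, which says that $\y\in\cE_p$.

So for $\y\notin\cE_p$ the curve $C$ is geometrically integral, or is the union of a line and a cubic, each defined over $\F_p$. In both cases $\sum_{P\in C(\F_p)}(1-\nu_p(P))=p+O(p^{1/2})$. On the other hand $\gamma_p\#(\cQ\cap\y^\perp)(\F_p)=p+O(1)$.
\end{proof}

In the rest of this section $\Lambda$ is a bounded neighbour, and $p\neq p'$ are primes outside $\cS$ that do not divide its level. We identify $\Lambda/p\Lambda$ with $\F_p^r$.

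\begin{lemma}\label{boxes}
\begin{enumerate}
\item The sum of $|\beta_p|$ over the points of $\Lambda$ in any ball of radius $R$ is $O(R^rp^{-2}+p^{(r-1)/2})$.
\item If $r=5$, then $\sum_P|\beta_p(P)|\,\alpha(\Lambda_P)\ll p^{14/5}$.
\item If $r=5$ and $U\geq1$, then $O(U^2+U^3/p)$ points $\y\in\Lambda$ satisfy $|\y|\leq U$, $Q(\y)=N$ and $\y\in\cE_p$.
\item If $r=5$ and $p'^2\leq p\leq U\leq pp'$, then $O(U^5p^{-2}p'^{-1}+p^2p'^3)$ points $\y\in\Lambda$ with $|\y|\leq U$ lie in both $\cE_p$ and $\cE_{p'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $1\leq R\leq p$. Use $|\beta_p|\ll1_Y+p^{-1}1_\cQ$, majorize the ball by a Gaussian, and apply Poisson summation and Lemma \ref{sp}.

(ii) A vector $\y\in\Lambda_P\setminus\Lambda$ determines $P$. So the sum is at most $O(p^2)$ plus the sum of $|\beta_p(\x)|$ over $\x\in\Lambda$ with $|\x|\leq p$ and $p^2\mid Q(\x)$. These $\x$ lie on $O(1)$ real hypersurfaces, and are covered by $O(p^{4/5})$ balls of radius $p^{4/5}$. By (i), each ball contributes $O(p^2)$.

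(iii) The form $Q$ is not constant on the irreducible threefold \eqref{exc}. So $\y$ is confined to a surface modulo $p$. Use the dimension bound if $U\leq p$, and Lemma \ref{count}(iii) if $U>p$.

(iv) If $\theta_i\notin\F_p$, an $\F_p$-point of \eqref{exc} also satisfies the conjugate equations. This leaves $O(p)$ classes, and hence $O(U^5/p^4)$ points. If $\theta_i\in\F_p$, then \eqref{exc} says that $\y$ lies in a sublattice $L$ of index $p$, and that $q(\y)\equiv0\,(\mathrm{mod}\,p)$ for a form $q$ of rank $4$ on $L/p\Lambda$. Insert a Gaussian majorant, and detect this congruence with the characters $e(jq/p)$.

For $j\neq0$, the complete Fourier sums of $1_L\,e(jq/p)$ have modulus $p^2$. Since $U\leq pp'$, Poisson summation shows that each of the $O(p'^3)$ classes in $\cE_{p'}$ contributes $O(p^2)$. The term $j=0$ is $p^{-1}$ times a count of points of $L$ in $\cE_{p'}$. The minima of $L$ satisfy $\lambda_4\ll p^{1/2}\leq U/p'$ and $\lambda_5\ll U$. In a reduced basis, the first four coordinates therefore have ranges $\gg p'$. For each value of the fifth, only $O(p'^3)$ of their $p'^4$ classes are allowed. So this term is $O(U^5p^{-2}p'^{-1})$.
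\end{proof}

The next two lemmas provide the cancellation between different primes.

\begin{lemma}\label{sieve}
Let $M\leq Z^{5/6}$, and let $A(\y)=\sum_{M<p\leq2M}\xi(p)a_p(\y)$ with $|\xi|\leq1$. Then
$$\sum_{\y\in\Lambda,\ |\y|\leq Z}|A(\y)|^2\ll Z^rM^{r-3}.$$
\end{lemma}

\begin{proof}
Insert the weight $\exp(-\pi|\y|^2/Z^2)$ and expand the square. The diagonal is $O(Z^rM^{r-3})$ by Lemma \ref{ap}. By \eqref{ft} and Poisson summation, a pair $p\neq p'$ contributes
$$\ll\frac{Z^r}{pp'}\sum_{\x\in\Lambda^*}|\beta_p(\x)\beta_{p'}(\x)|\exp\left(-\frac{\pi Z^2|\x|^2}{(pp')^2}\right).$$
We use $\beta_{p'}\ll1$ and Lemma \ref{boxes}(i), after multiplying $\x$ by $[\Lambda^*:\Lambda]$, which is bounded and prime to $p$. This gives $O(M^{2r-4}+Z^rM^{(r-5)/2})$. There are $O(M^2)$ pairs, and the result follows since $r\geq5$ and $M^{r+1}\leq Z^r$.
\end{proof}

\begin{lemma}\label{level}
If $r=5$ and $U\geq1$, then
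$$\sum_N\Big|\sum_{\y\in\Lambda,\ Q(\y)=N}a_p(\y)a_{p'}(\y)\exp(-\pi|\y|^2/U^2)\Big|^2\ll U^5(pp')^6.$$
\end{lemma}

\begin{proof}
Put $k=pp'$. The left side is $\int_0^1|\Theta(t)|^2dt$, where
$$\Theta(t)=\sum_{P,P'}\beta_p(P)\beta_{p'}(P')\,\Theta_L(t,\mathbf0),\qquad L=\Lambda\cap P^\perp\cap P'^\perp,$$
in the notation of Lemma \ref{count}, with $R=U$. By Witt's theorem and Hensel's lemma, the lattices $L\otimes\widehat\Z$ are all isometric. So the term $\w=\mathbf0$ in the Poisson expansion of $\Theta_L$ does not depend on $(P,P')$, and it cancels.

The lattice $L$ has covolume $\asymp k$. We also have $n_q\ll\gcd(q,k)^2$ and $\alpha(L^*)\ll k$, and the non-zero vectors of $L^*$ have length $\gg1/k$. Since $\sum|\beta_p\beta_{p'}|\ll k^2$, the bounds \eqref{theta} and \eqref{dual} give
$$\Theta(t)\ll k^2\gcd(q,k)\,U^{5/2}H^{3/4}\exp(-cH/k^2)$$
for some $c>0$. Square this and integrate, using \eqref{meas}.
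\end{proof}

\section{Lattices with short vectors}\label{cusp}

We begin with a bound for the rational points of $Y$.

\begin{lemma}\label{ypoints}
For $R\geq1$ there are $O(R^{r-3-1/40})$ vectors $\x\in\Z^r$ with $|\x|\leq R$ and $Q(\x)=G(\x)=0$.
\end{lemma}

\begin{proof}
For $r=5$, Salberger \cite{Salberger} has shown that a quartic del Pezzo surface has $O(R^{3/2+\varepsilon})$ rational points of height at most $R$ outside its lines. No line of $Y$ is rational, so each has at most one rational point. Summing over multiples gives the result.

Let $r\geq6$. Put $K=R^{1/20}$ and choose a good prime $p\asymp R^{3/2}K^{-7/4}$. The part of the real cone over $Y$ with $|\x|\leq R$ is covered by $O(K^{r-3})$ boxes. Each has one side $\asymp R$, then $r-3$ sides $\asymp R/K$, and two sides $\asymp R/K^2$. In each box we count the solutions modulo $p$ by Poisson summation. The dual box has all its sides $\gg p/R$. By the dimension bound, the exceptional vectors of Lemma \ref{sp} make up a proportion $\ll(R/p)^2\ll p^{-1/2}$ of it. So the total is
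$$\ll R^rK^{-4}p^{-2}+K^{r-3}p^{(r-2)/2}\ll R^{r-3}K^{-1/2}.\qedhere$$
\end{proof}

We need neighbours of all levels. Let $d\geq1$, and let $\x\in\Z^r$ satisfy $\gcd(\x,d)=1$ and $d^2\mid Q(\x)$. The right side of \eqref{nb} then defines an admissible lattice $L(\x,d)$, with $\alpha\ll d$. It depends only on the class of $\x$ in $\bP^{r-1}(\Z/d\Z)$, because $d^2\mid Q(\x+d\y)$ forces $d\mid\langle\x,\y\rangle$. Let $\cL_d$ be the set of those $L(\x,d)$ for which $d\mid G(\x)$.

As $Y$ is smooth, Hensel's lemma shows that $O(p^{i(r-3)})$ points of $Y$ modulo $p^{i+j}$ lie over any given point modulo $p^j$. This holds uniformly in $p$, $i$ and $j\geq0$. Using Lemma \ref{sp} at the good primes, we get
\begin{equation}\label{ld}
\#\cL_d\leq\#Y(\Z/d\Z)\ll d^{r-3}\prod_{p\mid d}(1+O(1/p)).
\end{equation}

\begin{prop}\label{moment}
There is $\delta>0$ such that
$$\sum_{d\leq D}\sum_{\Lambda\in\cL_d}\alpha(\Lambda)^{1+\delta}\ll D^{r-2}.$$
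\end{prop}

\begin{proof}
Let $\eta=1/40$, and consider the finite quantity
$$\cM(D)=\sup_{1\leq K\leq D}K^{2-r}\sum_{k\leq K}\sum_{\Lambda\in\cL_k}\alpha(\Lambda)\geq1.$$

\emph{Step 1: switching divisors.} Let $K\leq D$, and let $t$ exceed a suitable constant. Let $T(K,t)$ count the pairs $(k,\e)$ with $k\leq K$ and $\e\in\Z^r$ primitive, such that
$$Q(\e)=0,\qquad k\mid G(\e),\qquad|\e|\leq k/t.$$
We claim that
\begin{equation}\label{tkt}
T(K,t)\ll K^{r-2}\left(\cM(D)t^{2-r}+t^{3-r}(t/K)^\eta\right).
\end{equation}
We may assume $K/2<k\leq K$ and $t\leq K$. By Lemma \ref{ypoints}, the pairs with $G(\e)=0$ give the second term.

For the other pairs put $k'=|G(\e)|/k\ll K/t^2$, so that $k'\leq D$. Restrict $k'$ to a dyadic range $k'\asymp\mu K/t^2$, where $\mu\ll1$. The vector $\e/k'$ is isotropic and lies in $L(\e,k')\in\cL_{k'}$. It has length $O(R)$ with $R=t/\mu$, and $G(\e/k')\ll\mu R^2$. By Lemma \ref{count}(iv), this range contributes
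$$\ll\mu^\delta(t/\mu)^{r-2}(\mu K/t^2)^{r-2}\cM(D)=\mu^\delta(K/t)^{r-2}\cM(D).$$
Summing over dyadic $\mu$ proves \eqref{tkt}.

\emph{Step 2: counting lattices with a short vector.} Suppose that $L(\x,d)\in\cL_d$ has a non-zero vector of length at most $1/t$. This vector is isotropic. Write it as $g\e/k$, with $\e$ primitive and $g,k$ coprime positive integers. Then $d=kh$ for some $h$, and $\x$ is proportional to $\e$ modulo $k$. In particular $k\mid G(\e)$. Pairing with $\x/d$ gives
\begin{equation}\label{pair}
kd\mid g\langle\e,\x\rangle.
\end{equation}
Given $g,h,k,\e$, there are $O(p^{i(r-3)})$ choices for $\x$ at each $p^i\,\|\,h$. We claim that \eqref{pair} saves a further factor $p$ if $p$ is good and $p\nmid g$.

If $p\nmid k$, then $\x$ lies on a hyperplane section of $Y$ modulo $p$, as required. Suppose $p^j\,\|\,k$ with $j\geq1$, and scale so that $\x=\e+p^j\z$. The congruences for $Q$ and $G$ modulo $p^{j+1}$ confine $\z$ to an affine hyperplane of the $\F_p$-space $\e^\perp/\e$. By \eqref{pair}, the number $p^{2j}Q(\z)=Q(\x)-\langle\x,\e\rangle$ is divisible by $p^{2j+1}$, so $p\mid Q(\z)$. But $Q$ is non-singular on $\e^\perp/\e$, which has dimension at least $3$. So it vanishes on no affine hyperplane, and the claim follows.

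The number of lattices is therefore $\ll h^{r-3}w_g(h)$, where
$$w_g(h)=\prod_{p\mid h}C\prod_{p\mid h,\ p\nmid g}p^{-1}$$
for a constant $C$. We have $\sum_hw_g(h)h^{\eta-1}\ll g^\varepsilon$. By \eqref{tkt}, the number of pairs $(d,\Lambda)$ with $d\leq D$, $\Lambda\in\cL_d$ and $\lambda_1\leq1/t$ is
$$\ll\sum_{g,h}h^{r-3}w_g(h)\,T(D/h,gt)\ll D^{r-2}\left(\cM(D)t^{2-r}+t^{3-r}(t/D)^\eta\right).$$

\emph{Step 3: closing the recursion.} Put $\varrho=\lfloor r/2\rfloor$, so that $2\leq\varrho\leq r-3$. If $\lambda_1\asymp1/t$, then $t\ll D$ and $\alpha(\Lambda)\ll\min(t^\varrho,D)$ by \eqref{alpha}. For small $\delta$, the sum of $t^{\varrho(1+\delta)+2-r}$ over dyadic $t$ converges. Also
$$\min(t^\varrho,D)^{1+\delta}\,t^{-\varrho}(t/D)^\eta\leq D^{\delta-\eta/2},$$
since the left side is largest at $t=D^{1/\varrho}$. Using \eqref{ld} for bounded $t$, we conclude that
$$\sum_{d\leq D}\sum_{\Lambda\in\cL_d}\alpha(\Lambda)^{1+\delta}\ll D^{r-2}\cM(D)$$
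for all $D$. By H\"older's inequality and \eqref{ld}, this implies $\cM(D)\ll\cM(D)^{1/(1+\delta)}$. Hence $\cM(D)\ll1$.
\end{proof}

\begin{cor}\label{ui}
Let $0\leq f(d,\Lambda)\leq\Omega(d)$ for $d\leq D$ and $\Lambda\in\cL_d$, where $\sum_{d\leq D}\Omega(d)^b\ll_bD$ for all $b\geq1$. Let $0<\epsilon\ll1$. If $\sum_{d,\Lambda}f\leq\epsilon D^{r-2}$, then
$$\sum_{d,\Lambda}f(d,\Lambda)\,\alpha(\Lambda)\ll\epsilon^\delta D^{r-2}.$$
The same holds if $f$ depends only on $d$ and $\sum_df(d)\leq\epsilon D$.
\end{cor}

\begin{proof}
By \eqref{ld} and Cauchy--Schwarz, $\sum_{d,\Lambda}f^b\ll_b\epsilon^{1/2}D^{r-2}$ in both cases. Now apply H\"older's inequality and Proposition \ref{moment}.
\end{proof}

\section{Averaging over Kneser neighbours}\label{average}

Put $s=3$ and $(\vartheta_1,\vartheta_2,\vartheta_3)=(0.83,\,0.995,\,0.175)$ if $r=5$. Put $s=2$ and $(\vartheta_1,\vartheta_2)=(0.83,\,1.17)$ if $r\geq6$.

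\begin{prop}\label{tri}
There are $\eta,\delta>0$ with the following property. Suppose that $|\log M_j/\log Z-\vartheta_j|\leq\eta$ for all $j$. Then, for every bounded neighbour $\Lambda$ and every product weight $\xi$,
$$\sum_m\xi(m)\cB_m(\Lambda)\ll Z^{2r-4-\delta}.$$
\end{prop}

\begin{proof}
We apply Proposition \ref{afe}. All the comparisons of exponents below are strict. So we may suppress $\varepsilon$ and $\eta$, and take $M_j=Z^{\vartheta_j}$ and $1\leq U\leq Z/M_J$. This leaves only the sets $J$ with at most one element. Write $A_j=\sum_p\xi_j'(p)a_p$. Lemma \ref{sieve} gives
\begin{equation}\label{a1}
\sum_{\y\in\Lambda,\ |\y|\leq Z}|A_1(\y)|^2\ll Z^rM_1^{r-3}.
\end{equation}

\emph{The case $r\geq6$.} For $J=\emptyset$ we sum trivially over $p_2$. By Cauchy--Schwarz, Lemma \ref{count}(i) and \eqref{a1},
$$M_2^2\,U^{4-r}\|A_1a_{p_2}\|_U^2\ll M_2^2\,Z^{r+2}M_1^{r-3}\max|a_{p_2}|^2.$$
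By Lemma \ref{ap} this is $O(Z^{16}/M_1)$ if $r=6$, and $O(Z^{3r-4}M_2^2)$ if $r\geq7$. Both are $O(Z^{4r-8-\delta})$, as required.

For $J=\{j\}$ we treat each of the $O(Z^2)$ values of $m$ separately. Put $p=p_j$, so that $U\leq Z/p\leq p$. We have $|c_p|\leq\sum_P|\beta_p(P)|1_{\cO_P}$ and $\alpha(\Lambda_P)\ll p$. Lemma \ref{count}(ii) then gives
$$U^{2-r/2}\|F_{m,p}\|_U\ll U^{2-r/2}(Z^2/p)^{(r-3)/2}p^{r-2}U^{r-2}\ll Z^{3r/2-3}p^{-1/2}\ll Z^{2r-6-\delta}.$$

\emph{The case $r=5$, $J=\{1\}$ or $J=\{2\}$.} We argue in the same way, using Lemma \ref{boxes}(ii). Since $p\geq Z^{0.83}$,
$$U^{-1/2}\|F_{m,p}\|_U\ll\frac{Z^2}p\left(p^2U^{7/2}+p^{14/5}U^{5/2}\right)\ll Z^{11/2}p^{-5/2}+Z^{9/2}p^{-7/10}\ll Z^{3.92}.$$
The sum over $m$ is thus $O(Z^{5.92})$.

\emph{The case $r=5$, $J=\emptyset$.} Fix $p_2$. As $Z^{12}/M_2^2=Z^{10.01}$, we must show that
\begin{equation}\label{goal}
\|A_1a_{p_2}A_3\|_U^2\ll UZ^{10.01-\delta}.
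\end{equation}
Consider first the points outside $\cE_{p_2}$, where $a_{p_2}^2\ll M_2$. By Cauchy--Schwarz they contribute $\ll M_2\sum_N\rho_1(N)\rho_3(N)$, where
$$\rho_1(N)=\sum_{\substack{Q(\y)=N\\|\y|\leq U}}|A_1(\y)|^2,\qquad\rho_3(N)=\sum_{Q(\y)=N}|A_3(\y)|^2\exp(-\pi|\y|^2/U^2),$$
the sums being over $\Lambda$. For $p\leq Z$, Lemmas \ref{count}(i), \ref{ap} and \ref{boxes}(iii) give
$$\sum_{Q(\y)=N}a_p(\y)^2\exp(-\pi|\y|^2/U^2)\ll pU^3+p^2U^2\ll pUZ^2.$$
Hence $\rho_1\ll M_1^3UZ^2$, while $\sum_N\rho_1\ll M_1^2Z^5$ by \eqref{a1}. The diagonal part of $\rho_3$ is $O(M_3^2UZ^2)$ for each $N$. By Lemma \ref{level}, the off-diagonal part has $\ell^2$ norm $O(M_3^8U^{5/2})$. So these points contribute
$$\ll M_2\left(M_1^2M_3^2\,UZ^7+M_1^{5/2}M_3^8\,U^3Z^{7/2}\right)\ll U\left(Z^{10.005}+Z^{9.97}\right).$$

Now consider the points in $\cE_{p_2}$. There are $O(Z^5/M_2^2)$ of them with $|\y|\leq Z$. By Lemma \ref{boxes}(iv), and since $(M_2M_3)^4\leq Z^5$, only $O(Z^5/(M_2^2M_3))$ of them lie in a given $\cE_{p_3}$. So the sum of $|A_3|^2$ over them is $O(M_3^3Z^5/M_2^2)$. By Lemma \ref{boxes}(iii), $O(UZ^2/M_2)$ of them have $|\y|\leq U$ and a given value of $Q$. Using $A_1a_{p_2}\ll M_1^2M_2$ and Cauchy--Schwarz, they contribute
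$$\ll M_1^4M_2^2\cdot\frac{UZ^2}{M_2}\cdot\frac{M_3^3Z^5}{M_2^2}=UZ^{9.85}.$$
This proves \eqref{goal}.

\emph{The case $r=5$, $J=\{3\}$.} Fix $p_2$ and $p=p_3$. As $Z^{12}/(M_2M_3)^2=Z^{9.66}$, we must show that
$$\|A_1a_{p_2}c_p\|_U^2\ll UZ^{9.66-\delta}.$$
Here $\x=p\y$ lies in $\Lambda$ and has length at most $pU\ll Z$, and $A_1a_{p_2}$ takes the same value at $\x$ and $\y$. By Lemma \ref{count}(i),
$$\sum_{Q(\y)=N,\ |\y|\leq U}|c_p(\y)|\ll p^2(U^3+pU^{5/2})\ll UZ^2.$$
By Cauchy--Schwarz, the bound $c_p\ll1$ and \eqref{a1}, the points with $\x\notin\cE_{p_2}$ contribute
$$\ll UZ^2\cdot M_2M_1^2Z^5=UZ^{9.655}.$$
By Lemma \ref{boxes}(iii), applied to $\x$, the others contribute
$$\ll M_1^4M_2^2\cdot\frac{M_3UZ^2}{M_2}\cdot\frac{Z^5}{M_2^2}=UZ^{9.5}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{notmain}]
For $\varphi$ supported in a fixed compact set we have $E(\Lambda)\ll\|\varphi\|_\infty\alpha(\Lambda)$. By Proposition \ref{moment} and uniform approximation, it suffices to treat $\varphi$ as in \S\ref{unfold}. By Corollary \ref{ui}, we may replace the conditions on $d$ by a weight $\chi(d)w(d/D)$. Here $\chi$ is a Dirichlet character, and $w$ is smooth with compact support in $(0,1)$.

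For large $T$, let $\mathcal P_T$ be the set of products $m=p_1\cdots p_s$ with $T^{\vartheta_j}<p_j\leq T^{\vartheta_j+\eta/10}$. The sum of $1/p$ over each of these ranges is $\asymp1$. Let $\Omega_T(d)$ be the number of $m\in\mathcal P_T$ dividing $d$. The number of prime factors of $d$ in these ranges has all its moments bounded, uniformly in $T$, and hence so does $\Omega_T$. Put
$$\Sigma_T(D)=\sum_d\Omega_T(d)\chi(d)w(d/D)\sum_{P\in Y(\Z/d\Z)}E(L_P).$$
We claim that
\begin{equation}\label{claim}
\lim_{T\to\infty}\limsup_{D\to\infty}D^{2-r}|\Sigma_T(D)|=0.
\end{equation}

This implies the theorem, by the Tur\'an--Kubilius argument. Indeed, take large $T_1,\ldots,T_\ell$ whose ranges of primes are disjoint. The functions $\Omega_{T_i}$ are periodic and independent, with mean $\asymp1$ and variance $O(1)$. Let $\Omega$ be their sum, normalized to have mean $1$. Then $\sum_{d\leq D}|\Omega(d)-1|\ll\ell^{-1/2}D$ for large $D$. By Corollary \ref{ui}, inserting $\Omega(d)$ changes our sum by $O(\ell^{-\delta}D^{r-2})$. Now apply \eqref{claim}, and let $\ell\to\infty$.

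To prove \eqref{claim}, write $d=d'm$. Then
$$\Sigma_T(D)=\sum_{d'}\chi(d')\sum_{\Lambda}\sum_{\substack{m\in\mathcal P_T\\\gcd(m,d')=1}}\chi(m)\,w\Big(\frac{d'm}D\Big)\sum_{P\in\cQ(\Z/m\Z)}E(\Lambda_P)\prod_{p\mid m}1_Y(P\bmod p),$$
where $\Lambda$ runs over the neighbours in $\cL_{d'}$. Fix a large $A$. By Proposition \ref{moment}, the number of non-zero terms with $\alpha(\Lambda)>A$ is
$$\ll A^{-1}\sum_mm^{r-3}(D/m)^{r-2}\ll A^{-1}D^{r-2}.$$
By Corollary \ref{ui} they contribute $O(A^{-\delta}D^{r-2})$. We discard them, so that $\Lambda$ is bounded.

Next we replace $\prod1_Y$ by $\prod\beta_p$. By \eqref{beta}, the difference is a signed sum of $O(1)$ products, whose factors are $1_Y$, $\nu_p$ or $\gamma_p$ and are not all $1_Y$.

A product with no factor $\gamma_p$ is bounded, and is supported on a proportion $O(T^{-1/10})$ of $Y(\Z/m\Z)$. By Corollary \ref{ui} it contributes $O(T^{-\delta}D^{r-2})$.

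Otherwise, let $k>1$ be the product of the primes at which the factor is $\gamma_p$. Fix $k$, and fix $P$ modulo $m/k$. This gives a neighbour $\Lambda'\in\cL_{d''}$, where $d''=d'm/k\leq D/k$. Each $\Lambda'$ arises with a multiplicity bounded by a function of $d''$ with bounded moments. By Lemma \ref{hecke}, the sum over $P$ modulo $k$, with its weight $\prod_{p\mid k}\gamma_p$, is $O(k^{r-3}\alpha(\Lambda'))$. It is $o(k^{r-3})$ as $T\to\infty$ if $\alpha(\Lambda')\leq A$. Using Corollary \ref{ui} for the $\Lambda'$ with $\alpha(\Lambda')>A$, these products contribute
$$\ll\sum_kk^{r-3}(D/k)^{r-2}\left(A^{-\delta}+o(1)\right)\ll\left(A^{-\delta}+o(1)\right)D^{r-2}.$$

After the replacement the inner sum is $\cB_m(\Lambda)$, because each $\beta_p$ has sum zero. Split the $p_j$ into dyadic ranges, so that $d'\leq D/Z^2$ and $Z\gg T$. Mellin inversion of $w$ turns the coefficient of $\cB_m(\Lambda)$ into a product weight. By Proposition \ref{tri} and \eqref{ld}, each of the $O((\log T)^3)$ ranges contributes
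$$\ll_A(D/Z^2)^{r-2}Z^{2r-4-\delta}\ll T^{-\delta}D^{r-2}.$$
Letting $T\to\infty$ and then $A\to\infty$ proves \eqref{claim}.
\end{proof}

\section{End of the proof}\label{end}

We now deduce Theorem \ref{main}. Its hypothesis implies that $Y$ has no rational line when $r=5$. By the product formula, the adelic measure $\tau_\infty\prod_p\tau_p$ is unaffected by rational linear changes of the variables or of the equations. So we may work with \eqref{model}, provided that we allow congruence conditions. After a dilation, it suffices to prove that
\begin{equation}\label{final}
B^{2-r}\sum_\z W(\z/B)\,\Phi(\z)\longrightarrow\int W\,d\tau_\infty\int\Phi\prod_pd\tau_p,
\end{equation}
where $\z=(u,v,\x)$ runs over the integer solutions of \eqref{model}. Here $W\geq0$, and $\Phi\geq0$ is locally constant on $\widehat\Z^n$ and zero elsewhere.

\begin{lemma}\label{upper}
Let $0<\epsilon\ll1$, and let $\mathcal U$ be a set of at most $\epsilon B$ positive integers. Then \eqref{model} has $O(\epsilon^\delta B^{r-2})$ integer solutions with $u\in\mathcal U$ and $|\z|\ll B$.
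\end{lemma}

\begin{proof}
Let $u\asymp M$. Put $g=\gcd(\x)$, which divides $u$. Put $h=\gcd(g,u/g)$ and $d=u/(gh)$. Then $Q(\x/g)=(hd)^2$, and $u\mid G(\x)$ gives $d\mid G(\x/g)$. So $\y=\x/(gd)$ lies in a lattice of $\cL_d$. With $R=hB/M$ we have
$$Q(\y)=h^2,\qquad|\y|\ll R,\qquad G(\y)=h^2v/u\ll(M/B)R^2.$$
By Lemma \ref{count}(iv) and Corollary \ref{ui}, there is $\delta_1>0$ such that, for all small $\delta$, the number of solutions is
$$\ll\sum_g\sum_{h\mid g}\Big(\frac MB\Big)^{\delta_1}\Big(\frac{hB}M\Big)^{r-2}\Big(\frac M{gh}\Big)^{r-2}\Big(\frac{\epsilon Bgh}M\Big)^{\delta}\ll\epsilon^\delta\Big(\frac MB\Big)^{\delta_1-\delta}B^{r-2}.$$
Take $\delta<\delta_1$ and sum over dyadic $M\ll B$.
\end{proof}

By Lemma \ref{ypoints}, there are $O(B^{r-2-1/40})$ solutions with $u=0$. By Lemma \ref{upper} and the symmetry $\z\mapsto-\z$, we may therefore assume that $W$ is supported in $u>0$. Put $\iota(\y)=(1,G(\y),\y)$. The solutions with $u\neq0$ are the points $u\,\iota(\y)$ with $\y\in\cV$. In these coordinates, at every place,
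\begin{equation}\label{leray}
d\tau=|u|^{r-3}\,du\,d\sigma(\y).
\end{equation}

Let $\cS$ be the set of primes up to $K$, where $K$ is so large that $\Phi$ is a function $\Phi_\cS$ of the components in $\cS$. Write $u=u_0d$, with $u_0$ composed of primes in $\cS$ and $d$ prime to $\cS$. If $H$ is large in terms of $K$, only $O(B/K)$ integers $u\ll B$ have $u_0>H$ or $d$ not square-free. By Lemma \ref{upper} we may discard them, with an error $O(K^{-\delta}B^{r-2})$.

For $p\notin\cS$ with $p\nmid d$, the point $u\,\iota(\y)$ is $p$-integral if and only if $\y\in\Z_p^r$. For $p\mid d$, we replace the indicator function of $p$-integrality by $\sum_{P\in Y(\F_p)}1_{\cO_P}(\y)$. The two functions agree if $\y\notin\Z_p^r$. If $\y\in\Z_p^r$, then $\y\not\equiv\mathbf0\,(\mathrm{mod}\,p)$ since $Q(\y)=1$, and both are $O(p^{r-4})$.

To bound the error, let $g>1$ be the product of the primes $p\mid d$ with $\y\in\Z_p^r$. Then $g>K$, and $(u/g)\,\iota(\y)$ is an integer solution of size $O(B/g)$. By Lemma \ref{upper} the error is
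$$\ll\sum_{g>K}g^{r-4+\varepsilon}(B/g)^{r-2}\ll K^{-1/2}B^{r-2}.$$
The constants in these two error terms do not depend on $K$.

For each $u_0\leq H$ we are left with
$$\sum_d\sum_{P\in Y(\Z/d\Z)}\ \sum_{\substack{\y\in L_P\otimes\Z[1/\cS]\\Q(\y)=1}}W\Big(\frac{u_0d}B\,\iota(\y)\Big)\,\Phi_\cS\big(u_0d\,\iota(\y)\big).$$
As a function of $\y$, the summand is supported in a fixed compact subset of $\cV(\R)\times\cV(\Q_\cS)$. It depends continuously on $d/B$. Otherwise it depends only on $d$ modulo some $q$, whose prime factors we take to be exactly those in $\cS$. Split $d/B$ into short intervals, using Proposition \ref{moment} to control the error. Theorem \ref{notmain} then allows us to replace the sum over $\y$ by the corresponding integral times $\prod_{p\notin\cS}\sigma_p(\cV(\Z_p))$. This product is $1+O(1/K)$.

By Lemma \ref{sp}, the multiplicative function $\mu^2(d)\,d^{3-r}\#Y(\Z/d\Z)$ has mean value
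$$\prod_{p\notin\cS}\Big(1-\frac1p\Big)\Big(1+\frac{\#Y(\F_p)}{p^{r-2}}\Big)=1+O(1/K)$$
on each reduced class modulo $q$. Write $\Z_\cS=\prod_{p\in\cS}\Z_p$. By partial summation, $B^{2-r}$ times the sum above tends to
$$\big(1+O(1/K)\big)\int_0^\infty\!\!\int W(t\,\iota(\y))\,t^{r-3}\,d\sigma\,dt\ \cdot\ u_0^{2-r}\int_{\Z_\cS^\times}\int\Phi_\cS(u_0a\,\iota(\y))\,d\sigma\,da.$$
By \eqref{leray}, the first double integral is $\int W\,d\tau_\infty$. The last factor is the integral of $\Phi_\cS$ against $\prod_{p\in\cS}\tau_p$ over the set $u\in u_0\Z_\cS^\times$. Summing over $u_0$, and letting $H\to\infty$ and then $K\to\infty$, we obtain \eqref{final}. This proves Theorem \ref{main}.\qed

\end{document}
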